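\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\N{{\mathcal N}}
\def\ve{{\varepsilon}}
\def\vf{{\varphi}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\bf Near-Collision Index and the Radial Orbit Instability of Spherical Stellar Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A spherical steady state of the gravitational Vlasov--Poisson system whose distribution function decreases with the energy is linearly stable under spherical perturbations. It has been expected since the 1970s that bar-shaped perturbations grow when too many stars move on nearly radial orbits. We prove this radial orbit instability. Much as in the near-collision index theory of Hu and Ou, we cut each eccentric orbit into a radial arc and a passage by the centre. The arcs give a bounded contribution to a symmetric dispersion form, while the passages give an explicit term which drives its Morse index to infinity. As applications, we find infinitely many growing modes for weakly cusped states whose distribution function is unbounded at zero angular momentum, and arbitrarily many for smooth, compactly supported models close to them or close to the purely radial limit. The smooth models are nonlinearly unstable modulo translations, and their velocity anisotropy can be arbitrarily small.
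\end{abstract}

\bigskip
\noindent{\bf AMS Subject Classification:} 35Q83, 35Q85, 35B35, 70F16, 85A05

\bigskip
\noindent{\bf Key Words:} Vlasov--Poisson system, radial orbit instability, Morse index, near-collision orbits, nonlinear instability

\section{Introduction}

For a galaxy with phase space density $f(t,x,v)\ge0$, $x,v\in\R^3$, the gravitational Vlasov--Poisson system is
\begin{equation}\label{vp}
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad \Delta U=4\pi\rho,\qquad \rho=\int f\,dv .
\end{equation}
Put $r=|x|$, let $v_r$ be the radial velocity and let $v_t\ge0$ be the tangential speed. In a potential $U(r)$ each star conserves
$$E=\tfrac12|v|^2+U(r),\qquad L=|x\times v|=rv_t ,$$
so a function $f_0=F(E,L)$ which generates $U$ is a steady state. It is called \emph{isotropic} if $F$ does not depend on $L$. We study states of finite mass $M$ and radius $R$, and we normalize the potential by $U(R)=0$.

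\begin{defi}\label{adm}
The steady state $f_0=F(E,L)$ is \emph{admissible} if the following holds. The function $F$ is continuous for $L>0$, vanishes for $E\ge0$, and is $C^1$ for $E<0$, $L>0$, with $F_E\le0$ and $F_L\le0$. The potential is in $C^0[0,\infty)\cap C^2(0,\infty)$, and $\rho>0$ on $(0,R)$. Finally, for some $s\in[0,1)$,
\begin{equation}\label{w}
\int\big(|F_E|+r|F_L|\big)\,dv\le Cr^{-s}.
\end{equation}
\end{defi}

The condition $F_L\le0$ says that radial orbits are preferred, and (\ref{w}) allows a weak cusp at the centre.

Let $D=v\cdot\nabla_x-\nabla U\cdot\nabla_v$. A \emph{growing mode} of rate $\lambda>0$ is a nonzero $g\in L^1(\R^6)$ such that $e^{\lambda t}g$ solves the linearized equation, that is,
\begin{equation}\label{lin}
\lambda g+Dg=\nabla\phi\cdot\nabla_vf_0,\qquad \Delta\phi=4\pi\int g\,dv,\qquad\nabla\phi\in L^2(\R^3).
\end{equation}
We fix a real spherical harmonic $Y$ of degree two with mean square $1$. We write $\N(\lambda)$ for the number of linearly independent growing modes with rate larger than $\lambda$ and with $\phi=u(r)Y(x/r)$. These are the bar-shaped modes.

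The stability theory of states with $F_E<0$ is well developed in two cases. They are linearly stable under spherical perturbations \cite{DFB,KS}, and nonlinear versions of this fact are proved in \cite{GR,LMR1}. If they are isotropic, they are orbitally stable under all perturbations \cite{LMR2}; see also the survey \cite{Mo}. The remaining case is that of anisotropic states under non-spherical perturbations. Here astronomers expect the \emph{radial orbit instability}: a sphere with an excess of nearly radial orbits deforms into a bar.

This expectation goes back to the work of Antonov \cite{An} and of Polyachenko and Shukhman on purely radial systems (see \cite{FP}). It is supported by simulations \cite{MA,BGH} and is usually explained by Lynden-Bell's mechanism of slowly precessing orbits \cite{LB}. The work closest to ours is that of Palmer and Papaloizou \cite{PP}. By an asymptotic analysis of the slow resonance, they concluded that distribution functions unbounded as $L\to0$ have infinitely many growing modes. Goodman \cite{Go} used time reversibility to derive a variational test for instability. Growth rates for anisotropic polytropes and for nearly radial models were computed in \cite{PPS,PS}, and \cite{MP} is a review. On the mathematical side, Guo and Lin \cite{GL} proved instability criteria, and the unstable galaxies constructed from them in \cite{WGLZ} are not monotone in $E$. To our knowledge, the radial orbit instability has not been proved with full control of the linearized operator for any self-consistent state with $F_E<0$, and no such state has been shown to be nonlinearly unstable.

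Our first result proves the prediction of \cite{PP} for admissible states. No particular form of $F$ is assumed.

\begin{thm}\label{t1}
Let $f_0$ be admissible, and suppose that $F(E_*,L)\to\infty$ as $L\to0$ for some $E_*>U(0)$. Then $\N(\lambda)\to\infty$ as $\lambda\to0$. In particular there are infinitely many positive eigenvalues.
\end{thm}

For example, the generalized polytropes $F=(-E)_+^kL^{-s}$ have finite radius for $0<k<(7-3s)/2$ \cite{BFH}. By Theorem \ref{t1} they are unstable for every $s\in(0,1)$, however small.

The instability does not depend on $F$ being singular. Let $\vf$ be a continuous nondecreasing function which vanishes on $(-\infty,0]$ and is positive and $C^1$ on $(0,\infty)$. Each of the ansatz functions $F=\vf(-E)\chi(L)$ used below, together with a central value $U(0)=-\kappa<0$, determines a unique steady state (Lemma \ref{ode}). Consider first
\begin{equation}\label{soft}
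F=\vf(-E)\,(L^2+\delta^2)^{-s/2}.
\end{equation}

\begin{thm}\label{t2}
Fix $\vf$, $\kappa$ and $s\in(0,2)$, and suppose that the state (\ref{soft}) with $\delta=0$ has finite radius. Then for small $\delta>0$ the state (\ref{soft}) is admissible, and $\N(\lambda)\to\infty$ as $(\lambda,\delta)\to(0,0)$.
\end{thm}

Next we consider the limit in which all orbits become radial. Let $\chi\ge0$ be $C^1$, nonincreasing and compactly supported on $[0,\infty)$, with $16\pi^2\int_0^\infty\chi(L)L\,dL=1$. Put
\begin{equation}\label{G}
G(y)=\int_0^\infty\vf(y-\tfrac12w^2)\,dw .
\end{equation}

\begin{thm}\label{t3}
Suppose that $\vf(\eta)=o(\sqrt\eta)$ as $\eta\to\infty$ and that $G(y_1)>y_1$ for some $y_1>0$. For large $\kappa$ the state $F=\vf(-E)\chi(L)$ is admissible, and $L/\sqrt{MR}\to0$ uniformly on its support as $\kappa\to\infty$. For every $\Lambda>0$,
$$\N\big(\Lambda\sqrt{M/R^3}\big)\to\infty\qquad\text{as }\kappa\to\infty .$$
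\end{thm}

Thus arbitrarily many modes grow arbitrarily fast on the dynamical time scale of the galaxy. The hypotheses hold for $\vf=\eta^k$ with $0<k<1/2$, and for $\vf=Ae^{-1/\eta}$ with $A$ large.

If $\vf\in C^\infty(\R)$ and $\chi$ is a smooth function of $L^2$, the states of Theorems \ref{t2} and \ref{t3} belong to $C_c^\infty(\R^6)$. The next theorem then applies to them.

\begin{thm}\label{t4}
Let $f_0\in C_c^\infty(\R^6)$ be admissible, with $\N(0)\ge1$. There are $\ve_0,C>0$ and, for small $\ve>0$, smooth solutions $f^\ve$ of (\ref{vp}) with the following properties. The datum $f^\ve(0)$ is a volume preserving rearrangement of $f_0$, it satisfies $f^\ve(0)-f_0=O(\ve)$ in every $C^m$, and
$$\inf_{z\in\R^6}\|f^\ve(t_\ve)-f_0(\cdot-z)\|_{L^1}\ge\ve_0\qquad\text{for some }t_\ve\le C|\log\ve| .$$
\end{thm}

Anisotropy is commonly measured by $\beta(r)=1-\int v_t^2f_0\,dv\big/\big(2\int v_r^2f_0\,dv\big)$, or by the global ratio $2\iint v_r^2f_0\big/\iint v_t^2f_0$. An empirical threshold near $1.7$ for this ratio was proposed in \cite{FP} and questioned in \cite{PP,PPS}. We show that no such threshold guarantees stability, even among smooth states.

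\begin{cor}\label{c5}
Let $\vf\in C^\infty(\R)$ with $\vf'>0$ on $(0,\infty)$, and let $f_0=\vf(-E)$ be an isotropic state of finite radius. There are steady states $f_j\in C_c^\infty(\R^6)$, with $F_E<0$ for $E<0$, such that $f_j\to f_0$ in $L^p$ for all $1\le p<\infty$, $\sup_r|\beta_j(r)|\to0$, and every $f_j$ is nonlinearly unstable in the sense of Theorem \ref{t4}.
\end{cor}

So the theorem of \cite{LMR2} does not extend to states that are only close to isotropic in this sense.

The idea of looking for a diverging index near collision comes from Hu and Ou \cite{HO}, who studied elliptic relative equilibria of the $n$-body problem as the eccentricity tends to $1$. After a blow up, their orbit breaks into a radial piece and a collision piece. They compute the index piece by piece, simplify it by brake symmetry, and deduce infinitely many degenerate parameter values when it diverges. Our argument resembles this scheme, but treats all the stars at once. Our index is the Morse index of a dispersion form $Q_\lambda$, and its degenerate parameter values are the growth rates. The main step is an estimate, uniform in $\lambda$, which isolates the contribution of the passages by the centre (Proposition \ref{crit}). No theorem of \cite{HO} is needed.

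Our results bound $\N$ from below only, and they do not locate the stability boundary of a given family. We do not linearize at the singular states (\ref{soft}) with $\delta=0$ and $s\ge1$, for which $F_L$ is not integrable.

In \S2.1 we reduce the count of growing modes to a Morse index, and in \S2.2 we blow up the passage by the centre. The collision term is computed in \S3.1, and the approximation theorem is proved in \S3.2. Theorems \ref{t1}--\ref{t3} follow in \S4. Theorem \ref{t4} and Corollary \ref{c5} are proved in \S5.

\section{Reduction and blow up}

We begin with some facts about an admissible state. We have $r^2U'=M(r)>0$, where $M(r)$ is the mass inside radius $r$. In the formula $\rho(r)=\int F(\frac12|v|^2+U(r),rv_t)\,dv$ the integrand is nonincreasing in $r$. Moreover, an upward shift of $E$ strictly lowers $\int F\,dv_r$ whenever this integral is positive. Hence $\rho$ is strictly decreasing on $(0,R)$. Integrating by parts in $v_r$ and in $v_t$, we get
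\begin{equation}\label{mom}
\rho=\int|F_E|v_r^2\,dv\le Cr^{-s},\qquad \int L|F_L|\,dv=2\rho-\int|F_E|v_t^2\,dv\le2\rho .
\end{equation}

\subsection{Reduction by brake symmetry}

Let $\Phi_t$ be the flow of $D$. An orbit with $E<0$ and $L>0$ lies in a plane, where it has polar coordinates $(r(t),\theta(t))$ with $\dot\theta=L/r^2$. Since $r^3U'$ is increasing, a non-circular orbit oscillates between a pericentre and an apocentre, with some period $T=T(E,L)$. We put $t=\theta=0$ at an apocentre. Then
\begin{equation}\label{brake}
r(-t)=r(t),\qquad\theta(-t)=-\theta(t),\qquad\theta(t+T)=\theta(t)+\pi+\alpha ,
\end{equation}
which defines the \emph{precession angle} $\alpha=\alpha(E,L)$. The first two identities are the brake symmetry of the orbit. On rotation invariant functions, $dx\,dv=8\pi^2L\,dL\,dE\,dt$, where $t$ runs over one period.

Let $H$ be the completion of $C_c^\infty(0,\infty)$ in the norm $\|u\|_H^2=\int_0^\infty(r^2u'^2+6u^2)\,dr$. Write $\gamma=\theta(t)-\theta(t-\tau)$ and $P(\gamma)=\frac14+\frac34\cos2\gamma$. On each orbit define
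\begin{align*}
A_\lambda(u,\tilde u)&=\int_0^T\tilde u(r(t))\Big\{u(r(t))-\lambda\int_0^\infty e^{-\lambda\tau}u(r(t-\tau))P(\gamma)\,d\tau\Big\}dt,\\
B_\lambda(u,\tilde u)&=\int_0^T\tilde u(r(t))\int_0^\infty e^{-\lambda\tau}u(r(t-\tau))\sin2\gamma\,d\tau\,dt .
\end{align*}
The substitution $t\mapsto\tau-t$ and (\ref{brake}) show that both forms are symmetric. By the Cauchy--Schwarz inequality,
\begin{equation}\label{AB}
0\le A_\lambda(u,u)\le2\int_0^Tu^2dt,\qquad|B_\lambda(u,u)|\le\frac1\lambda\int_0^Tu^2dt .
\end{equation}
The \emph{dispersion form} is the symmetric form on $H$ given by
\begin{equation}\label{Q}
Q_\lambda(u,\tilde u)=\langle u,\tilde u\rangle_H+8\pi^2\iint\Big(F_EA_\lambda(u,\tilde u)+\frac32F_LB_\lambda(u,\tilde u)\Big)L\,dL\,dE .
\end{equation}
Let $i(\lambda)$ be its Morse index. The continuation in $\lambda$ in the next proof is the one used in \cite{Go,GL}.

\begin{prop}\label{index}
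For every admissible state and every $\lambda>0$ we have $\N(\lambda)\ge i(\lambda)$.
\end{prop}

\begin{proof}
We first show that each nonzero $u\in\ker Q_\lambda$ gives a growing mode. Let $\phi=uY$, so that $\|\nabla\phi\|_{L^2}^2=4\pi\|u\|_H^2$. We have
$$h:=\nabla\phi\cdot\nabla_vf_0=F_E\,D\phi+F_L\,\partial_\theta\phi ,$$
where $\partial_\theta$ is the angular derivative in the plane of the orbit. By (\ref{w}), $h\in L^1$. Hence $g=\int_0^\infty e^{-\lambda\tau}h\circ\Phi_{-\tau}\,d\tau$ belongs to $L^1$ and solves $\lambda g+Dg=h$. An integration by parts gives
$$g=F_E\Big(\phi-\lambda\int_0^\infty e^{-\lambda\tau}\phi\circ\Phi_{-\tau}\,d\tau\Big)+F_L\int_0^\infty e^{-\lambda\tau}(\partial_\theta\phi)\circ\Phi_{-\tau}\,d\tau .$$
Fix $x$, $v_r$, $v_t$ and average over the direction of the tangential velocity. The direction of the star at time $-\tau$ then runs over the circle of angular radius $\gamma$ about $x/r$. On this circle $Y$ has mean $P(\gamma)Y(x/r)$, because $P(\gamma)$ is the second Legendre polynomial of $\cos\gamma$. The mean of $\partial_\theta Y$ is $-P'(\gamma)Y(x/r)=\frac32\sin2\gamma\,Y(x/r)$. So $\int g\,dv$ is a radial function times $Y$, and
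$$Q_\lambda(u,\tilde u)=\frac1{4\pi}\int\nabla\phi\cdot\nabla(\tilde uY)\,dx+\iint g\,\tilde uY\,dx\,dv .$$
Thus $\Delta\phi=4\pi\int g\,dv$ away from the origin. The origin is removable, since $\nabla\phi\in L^2$ and $g\in L^1$. Hence $g$ is a growing mode, and $u\mapsto g$ is injective.

By (\ref{w}),
$$\iint(|F_E|+|F_L|)\,u^2\,dx\,dv\le C\int_0^Rr^{1-s}u^2\,dr ,$$
and the right side is a compact form on $H$. By (\ref{AB}), $Q_\lambda$ is therefore represented by the identity plus a compact self-adjoint operator. This operator is norm continuous in $\lambda>0$, because $e^{-\lambda\tau}$ is continuous in $\lambda$ as an element of $L^1(d\tau)$. As $\lambda\to\infty$, the $B_\lambda$ term tends to $0$ in norm. The $A_\lambda$ term tends to $0$ for each $u$ and is dominated by a fixed compact form, so it also tends to $0$ in norm. Hence $Q_\lambda>0$ for large $\lambda$. The min-max eigenvalues of $Q_\lambda$ are continuous in $\lambda$, so each of the $i(\lambda)$ negative ones vanishes at some $\mu>\lambda$. This gives $\sum_{\mu>\lambda}\dim\ker Q_\mu\ge i(\lambda)$.
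\end{proof}

\subsection{Blow up of the passage by the centre}

In this subsection $U$ is any potential with $U(R)=0$ and $r^2U'=M(r)$, generated by a continuous density which is strictly decreasing on $(0,R)$ and zero for $r\ge R$. Orbits are non-circular, with $E<0$ and $L>0$. We first record some classical bounds.

\begin{lem}\label{classical}
We have $T\le T_0:=2\pi\sqrt{R^3/M}$ and
$$\pi<\pi+\alpha\le2\pi\Big(1+\min\frac{4\pi\rho r^4}{L^2}\Big)^{-1/2},$$
where the minimum is taken along the orbit.
\end{lem}

\begin{proof}
The function $\zeta=r^2$ satisfies $\ddot\zeta=4E-4U-2rU'$, and so
\begin{equation}\label{zeta}
\dddot\zeta+\big(4\pi\rho+M(r)/r^3\big)\dot\zeta=0 .
\end{equation}
The coefficient is at least $M/R^3$, and consecutive zeros of $\dot\zeta$ are $T/2$ apart. Sturm comparison gives $T\le T_0$. Similarly $w=1/r$, as a function of $\theta$, satisfies $w''+w=M(r)/L^2$. Hence $w'''+(1+4\pi\rho r^4/L^2)w'=0$, which gives the upper bound for $\alpha$.

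Since $U'/r=M(r)/r^3$ is strictly decreasing, $U$ is a strictly concave function of $r^2$. The harmonic potential $c_1+c_2r^2$ that agrees with $U$ at the two turning points lies strictly below $U$ between them. Its orbit with the same $(E,L)$ has the same turning points and a larger radial speed, and it advances by exactly $\pi$ in one radial period. Since $d\theta=L\,dr/(r^2\dot r)$, we get $\alpha>0$.
\end{proof}

To resolve the passage by the centre we use scale invariant variables, with $\theta$ as the time. Let $\psi$ be the angle from $x$ to $v$, so that $\sin\psi=L/(r|v|)$. The direction $\theta+\psi$ of the velocity turns at the rate $LU'/(r|v|^2)$. Therefore
\begin{equation}\label{blow}
\frac{d\psi}{d\theta}=-1+\frac{rU'}{|v|^2}.
\end{equation}
The passage is close to a straight line when the last term is small. This is ensured by the condition
\begin{equation}\label{C}
rU'(r)\le\tfrac25\big(U(a)-U(r)\big)\qquad\text{for }0<r\le b,
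\end{equation}
where $0<b<a<R$. Put $L_1=\min\big\{b\sqrt{2(U(a)-U(b))},\ \pi b^2/(12T_0)\big\}$.

\begin{lem}\label{passage}
Assume (\ref{C}), and let $U(a)\le E<0$ and $0<L<L_1$. Then:

(a) $0<\alpha\le\pi/3$;

(b) if $b'$ lies between the pericentre and $b$, then
$\displaystyle\frac\alpha L\ge2\int_{b'}^b\frac{U'}{r|v|^3}\,dr-\frac\pi{L_1}$;

(c) if $U'\le Cr^{1-s}$ with $s<1$, then $\alpha\le C'L$, with $C'$ independent of $(E,L)$.
\end{lem}

\begin{proof}
The orbit crosses $r=b$, since $\dot r^2>0$ there. Cut the outgoing half of the orbit into the passage $\{r\le b\}$ and the arc $\{r\ge b\}$. Let $\theta_+$ and $\theta_0$ be the angles which they sweep. Then $\pi+\alpha=2(\theta_++\theta_0)$ and $0\le\theta_0\le LT_0/(2b^2)$. At the pericentre $\psi=\pi/2$, so (\ref{blow}) gives
\begin{equation}\label{split}
\theta_+=\frac\pi2-\psi_b+\int_{r\le b}\frac{rU'}{|v|^2}\,d\theta,\qquad 0<\psi_b\le\frac{\pi L}{2L_1},
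\end{equation}
where $\psi_b$ is the value of $\psi$ at $r=b$.

By (\ref{C}), $rU'\le|v|^2/5$ on the passage. Hence $\theta_+\le5\pi/8$ and $\alpha\le\pi/4+LT_0/b^2\le\pi/3$. This proves (a). Part (b) follows from (\ref{split}) and $d\theta\ge L\,dr/(r^2|v|)$.

For (c), note that $|v|^2\ge2(U(a)-U(b))$ on the passage, so that $\frac{d^2}{dt^2}r^2=2|v|^2-2rU'\ge c>0$ there. Thus $r\ge c'|t-t_p|$, where $t_p$ is the time of the pericentre. The integral in (\ref{split}) equals $L\int U'r^{-1}|v|^{-2}dt$, which is at most $CL\int_0^{T_0}t^{-s}dt$.
\end{proof}

\section{Collision term and approximation theorem}

\subsection{The collision term}

We now split $B_\lambda$ into a part coming from one arc and a part coming from the earlier passages by the centre. On each orbit put
\begin{equation}\label{KX}
K_\lambda=\frac{\sin2\alpha}{2(\cosh\lambda T-\cos2\alpha)},\qquad
X_\lambda(u)=\int_{-T/2}^{T/2}u(r(t))\cos2\theta(t)\cosh\lambda t\,dt .
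\end{equation}
Note that $K_0=\frac12\cot\alpha$.

\begin{prop}\label{crit}
Let $f_0$ be admissible, and let $u\in C_c^\infty(a,\infty)$ with $a>0$. For every $\lambda>0$,
\begin{equation}\label{main}
Q_\lambda(u,u)\le\|u\|_H^2+\frac{24\pi^2R^3}{a^2}\|u\|_\infty^2-12\pi^2\iint|F_L|\,K_\lambda\,X_\lambda(u)^2\,L\,dL\,dE .
\end{equation}
\end{prop}

\begin{proof}
Fix an orbit and let $z(t)=u(r(t))e^{2i\theta(t)}$. By (\ref{brake}), $z(-t)=\overline{z(t)}$ and $z(t+T)=e^{2i\alpha}z(t)$. We have
$$B_\lambda(u,u)=\operatorname{Im}\int_{-T/2}^{T/2}\int_{-\infty}^te^{-\lambda(t-t')}z(t)\overline{z(t')}\,dt'\,dt .$$
Let $B^0$ be the part where $t'>-T/2$, that is, where no pericentre lies between $t'$ and $t$. The part with exactly $j\ge1$ pericentres between them is the imaginary part of $e^{-j(\lambda T-2i\alpha)}Z^2$, where
$$Z=\int_{-T/2}^{T/2}e^{-\lambda t}z(t)\,dt=X_\lambda(u)-i\int_{-T/2}^{T/2}u(r(t))\sin2\theta(t)\sinh\lambda t\,dt .$$
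Summing over $j$, we get
\begin{equation}\label{sum}
B_\lambda(u,u)=B^0+\operatorname{Im}\frac{Z^2}{e^{\lambda T-2i\alpha}-1},\qquad
\operatorname{Im}\frac1{e^{\lambda T-2i\alpha}-1}=K_\lambda .
\end{equation}

If $|t|\le T/2$ and $u(r(t))\ne0$, then $r\ge a$ between the times $0$ and $t$. Hence $|\theta(t)|\le\theta_*:=LT/(2a^2)$. Let $J=\int_{-T/2}^{T/2}|u(r(t))|\,dt$. Then $|B^0|\le2\theta_*J^2$ and
$$|\operatorname{Im}Z|\le2\theta_*J\sinh\tfrac{\lambda T}2,\qquad|Z|\le J\cosh\tfrac{\lambda T}2 .$$
So $|Z^2-X_\lambda(u)^2|\le2\theta_*J^2\sinh\lambda T$. On the other hand $|e^{\lambda T-2i\alpha}-1|\ge e^{\lambda T}-1\ge\sinh\lambda T$. It follows that
$$\big|B_\lambda(u,u)-K_\lambda X_\lambda(u)^2\big|\le4\theta_*J^2\le2a^{-2}LT^3\|u\|_\infty^2 .$$
We insert this in (\ref{Q}) and drop the term $F_EA_\lambda\le0$. By (\ref{mom}) and Lemma \ref{classical}, the total error is at most
$$3a^{-2}T_0^2\|u\|_\infty^2\iint L|F_L|\,dx\,dv\le6a^{-2}T_0^2M\|u\|_\infty^2=24\pi^2R^3a^{-2}\|u\|_\infty^2 .\qedhere$$
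\end{proof}

The first two terms on the right of (\ref{main}) depend neither on $\lambda$ nor on $F$. We call the last one the \emph{collision term}.

\subsection{The approximation theorem}

\begin{thm}\label{approx}
Let $f_n=F_n(E,L)$ be admissible states, and let $\lambda_n>0$ be a bounded sequence. Assume:

(i) $R_n\to R\in(0,\infty)$ and $U_n\to U$ in $C^2_{\rm loc}(0,\infty)$, where $U'>0$, and $\Delta U>0$ for $0<r<R$;

(ii) all $U_n$ satisfy (\ref{C}) with the same $0<b<a<R$;

(iii) there is $a'\in(a,R]$ such that, for every compact interval $I\subset(U(a),U(a'))$ of positive length and every sufficiently small $L_0>0$,
\begin{equation}\label{div}
\int_I\int_0^{L_0}|\partial_LF_n|\,K_{\lambda_n}\,L\,dL\,dE\to\infty .
\end{equation}
Here $K_{\lambda_n}$ is computed in the potential $U_n$. Then $i_n(\lambda_n)\to\infty$, and hence $\N_n(\lambda_n)\to\infty$.
\end{thm}

\begin{proof}
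By (i), the masses $M_n$ converge to a positive limit. So the periods are uniformly bounded, and Lemma \ref{passage} holds for all large $n$ with a common $L_1>0$. Fix $N$. Let $\mathcal U$ be the span of $N$ nonnegative bump functions whose supports are disjoint intervals in $(a,a')$. Suppose that $i_n(\lambda_n)<N$ along a subsequence. Then there are $u_n\in\mathcal U$ with $\|u_n\|_H=1$ and $Q_{\lambda_n}(u_n,u_n)\ge0$. We may assume that $u_n\to u\ne0$ and $\lambda_n\to\lambda\ge0$. By Proposition \ref{crit}, the integrals
\begin{equation}\label{bdd}
\iint|\partial_LF_n|\,K_{\lambda_n}X_{\lambda_n}(u_n)^2\,L\,dL\,dE
\end{equation}
are bounded above. Only orbits with $E\ge U_n(a)$ contribute to them.

Consider first the orbits with $L\ge L_1$. Along them $U_n(r)\le-L_1^2/(2r^2)$. Condition (\ref{C}) implies $|U_n(r)|\le Cr^{-2/5}$ for $r\le b$. Hence these orbits stay in a fixed compact subinterval of $(0,R)$, on which $\rho_n\ge c>0$ for large $n$, and their angular momenta are bounded. Lemma \ref{classical} gives $\alpha\le\pi-c'$. If $K_{\lambda_n}<0$, then $K_{\lambda_n}\ge\frac12\cot\alpha$, so in all cases $K_{\lambda_n}\ge-C$. Also $X_{\lambda_n}(u_n)^2\le CT$. By (\ref{mom}), the part of (\ref{bdd}) with $L\ge L_1$ is therefore at least
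$$-C\iint_{L\ge L_1}|\partial_LF_n|\,dx\,dv\ge-2CM_n/L_1 .$$

For $L<L_1$ the integrand is nonnegative, by Lemma \ref{passage}(a). Let $r_0=\min\operatorname{supp}u$. The function $u$ has a strict sign on some interval $(r_0,r_1)$. Take the radial orbit of $U$ whose apocentre is the midpoint of this interval. On its fall to $r=a$ we have $\theta=0$, and $u$ does not change sign. Hence $X_\lambda(u)\neq0$ on this orbit. The arc from the apocentre to $r=a$ depends continuously on the potential and on $(E,L)$. So there are $I\subset(U(a),U(a'))$, $c>0$ and a small $L_0\in(0,L_1)$ such that $|X_{\lambda_n}(u_n)|\ge c$ on $I\times(0,L_0]$ for large $n$. By (\ref{div}), the integrals (\ref{bdd}) tend to $+\infty$. This is a contradiction. The last assertion follows from Proposition \ref{index}.
\end{proof}

\section{Applications}

\subsection{Cusped states and their smooth neighbours}

\begin{proof}[Proof of Theorem \ref{t1}]
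We apply Theorem \ref{approx} to the constant sequence $f_0$ and to any $\lambda_n\to0$. Choose $0<a<a'<R$ with $U(a')\le E_*$. By (\ref{mom}), $U'\le Cr^{1-s}$, so (\ref{C}) holds for small $b$. By Lemma \ref{passage}(a) and (c), for small $L$ we have $K_{\lambda_n}\ge0$ and $K_{\lambda_n}\to\frac12\cot\alpha\ge c/L$. By Fatou's lemma, the lower limit in (\ref{div}) is at least
$$c\int_I\int_0^{L_0}|F_L|\,dL\,dE .$$
This is infinite, because $F(E,L)\ge F(E_*,L)\to\infty$ as $L\to0$ for every $E\in I$. Each $\ker Q_\mu$ is finite dimensional, so infinitely many distinct rates occur.
\end{proof}

For $F=\vf(-E)\chi(L)$, the function $y=-U$ solves
\begin{equation}\label{volt}
y(r)=\kappa-4\pi\int_0^r\tau\Big(1-\frac\tau r\Big)\varrho(\tau,y(\tau))\,d\tau,\qquad
\varrho(r,y)=\int\vf(y-\tfrac12|v|^2)\chi(rv_t)\,dv .
\end{equation}
The radius is the zero of $y$, if there is one.

\begin{lem}\label{ode}
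Let $\chi$ be as in Theorem \ref{t3}, or let $\chi=(L^2+\delta^2)^{-s/2}$ with $0\le s<2$ and $\delta\ge0$. Then (\ref{volt}) has a unique continuous solution on $[0,\infty)$. In the second case the solution depends continuously on $(s,\delta)$ in $C^0_{\rm loc}[0,\infty)\cap C^2_{\rm loc}(0,\infty)$, having finite radius is an open condition, and $R$ is continuous. A solution of finite radius gives an admissible state, unless $\delta=0$ and $s\ge1$.
\end{lem}

\begin{proof}
In all cases $\chi\le CL^{-s}$, where $s=0$ in the first case. So $0\le\varrho\le Cr^{-s}$ for $y\le\kappa$, and for $y>0$
$$0\le\partial_y\varrho\le Cr^{-s}\int_0^y\vf'(\eta)(y-\eta)^{(1-s)/2}\,d\eta .$$
The last integral is locally bounded on $y>0$, and $\tau^{1-s}$ is integrable at $0$. This gives existence and uniqueness as long as $y>0$. If $y$ reaches $0$, it does so with negative slope, and from there on $\varrho=0$.

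The solutions are equicontinuous, with $0\le\kappa-y\le Cr^{2-s}$. Continuous dependence follows from the Arzel\`a--Ascoli theorem, uniqueness and the equation. The zero of $y$ is simple, so it persists. Finally, (\ref{w}) holds with exponent $0$ when $\chi$ and $\chi'$ are bounded. For $\chi=L^{-s}$ with $s<1$ it holds with exponent $s$, by the bound above and the local integrability of $v_t^{-s-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $(\lambda_n,\delta_n)\to(0,0)$. Lemma \ref{ode} gives admissibility and condition (i) of Theorem \ref{approx}, where $U$ is the potential of the state with $\delta=0$. Its density is strictly decreasing on $(0,R)$. Fix $a\in(0,R)$ and put $a'=R$. Since $rU_n'\le Cr^{2-s}$ uniformly in $n$, condition (ii) holds for small $b$.

For fixed $E\in I$ and small $L>0$, the precession angles of $U_n$ converge to the precession angle $\alpha\in(0,\pi/3]$ of $U$. Hence $0\le K_{\lambda_n}\to\frac12\cot\alpha$. By Fatou's lemma, the lower limit in (\ref{div}) is at least
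$$\frac s2\int_I\vf(-E)\int_0^{L_0}L^{-s}\cot\alpha\,dL\,dE .$$
If $s\ge1$, this is infinite because $\cot\alpha\ge1/\sqrt3$. If $s<1$, it is infinite because $\cot\alpha\ge c/L$, by Lemma \ref{passage}(c).
\end{proof}

\subsection{The purely radial limit}

\begin{proof}[Proof of Theorem \ref{t3}]
We first construct the limit of the rescaled states. Put $V=rU'=M(r)/r$. In the variable $\xi=\log r$,
\begin{equation}\label{sys}
\frac{dy}{d\xi}=-V,\qquad\frac{dV}{d\xi}=-V+S,\qquad
S=4\pi r^2\rho=16\pi^2\int_0^\infty\chi(L)\,G\Big(y-\frac{L^2}{2r^2}\Big)L\,dL\le G(y).
\end{equation}
Since $G(y)\le\sqrt{2y}\,\vf(y)=o(y)$, there is $y_0>y_1$ with $G(y)\le y/8$ for $y\ge y_0$. Let $\kappa>2y_0$. We claim that
\begin{equation}\label{quarter}
V\le y/4\qquad\text{as long as }y\ge y_0 .
\end{equation}
Indeed, $V\to0$ as $r\to0$, and wherever $V=y/4$ we have $\frac d{d\xi}(V-y/4)\le-\frac3{16}y+\frac18y<0$.

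The function $y$ reaches $y_0$ at some radius $r_\kappa$. Otherwise $S$ and $V$ would have positive limits as $r\to\infty$, which would force $y\to-\infty$. Since $\chi$ is bounded, $\rho\le C\kappa G(\kappa)\le C\kappa^2$, and so $y\ge\kappa/2$ at $r=c\kappa^{-1/2}$. Then (\ref{quarter}) gives $r_\kappa\ge c\kappa^{-1/2}(\kappa/2y_0)^4\to\infty$.

We replace $f$ by $r_\kappa^2f(r_\kappa t,r_\kappa x,v)$. This preserves (\ref{vp}) and the ratios $L/\sqrt{MR}$ and $\lambda/\sqrt{M/R^3}$. With $\delta=1/r_\kappa\to0$ we now have
$$F=\vf(-E)\,\delta^{-2}\chi(L/\delta),\qquad y(1)=y_0,\qquad y\le y_0r^{-1/4}\quad\text{for }r\le1 .$$
The functions $y$, $V$, $S$ are locally bounded on $(0,\infty)$, uniformly in $\kappa$. So every sequence $\kappa_n\to\infty$ has a subsequence along which the potentials converge in $C^2_{\rm loc}(0,\infty)$. It suffices to prove the theorem along such a subsequence.

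The limit solves (\ref{sys}) with $S=G(y)$. Since $V\ge0$, the limit satisfies
$$V(\xi)\ge\int_{-\infty}^\xi e^{\xi'-\xi}G(y(\xi'))\,d\xi'\ge G(y(\xi)).$$
In particular $V\ge G(y_0)>0$ for $r\le1$, and $y\to\infty$ as $r\to0$. Also $y$ reaches $y_1$ at some radius $r_1>1$, where $M(r_1)/r_1\ge G(y_1)>y_1$. For $r\ge r_1$ we have $y(r)\le y_1-M(r_1)(r_1^{-1}-r^{-1})$, so $y$ has a simple zero $R$. Therefore the states are admissible for large $n$, and condition (i) of Theorem \ref{approx} holds. The rescaled masses and radii have positive limits, while $L\le C\delta_n$ on the supports. This proves the assertion about $L/\sqrt{MR}$.

Take $a=1$ and $a'=R$, and choose $b<1$ with $y(b)>3y_0$. For $r\le b$ and large $n$, (\ref{quarter}) gives $V_n\le y_n/4\le\frac25(y_n-y_0)$. This is condition (ii).

It remains to check (iii) for the bounded sequence $\lambda_n=\Lambda\sqrt{M_n/R_n^3}$. Let $E\in I$ and $0<L\le C\delta_n$. By Lemma \ref{passage}(a) and the bound on $T$, we have $K_{\lambda_n}\ge c\alpha$. Fix $b'\in(0,b)$. For large $n$ all these orbits have pericentre below $b'$. On $[b',b]$ we have $V_n\ge G(y_0)/2$ and $|v|^2\le2y_0r^{-1/4}$. Lemma \ref{passage}(b) gives
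$$\frac\alpha L\ge c\int_{b'}^br^{-13/8}\,dr-C,$$
with constants independent of $b'$ and $n$. Since $b'$ is arbitrary, $K_{\lambda_n}/L\to\infty$ uniformly on these orbits. On the other hand,
$$\int_0^\infty|\partial_LF_n|\,L^2\,dL=2\vf(-E)\int_0^\infty\chi(L)L\,dL=\frac{\vf(-E)}{8\pi^2}$$
is independent of $n$ and bounded below on $I$. Hence (\ref{div}) holds, and Theorem \ref{approx} applies.
\end{proof}

\section{Nonlinear instability}

We follow the bootstrap scheme of Guo and Strauss \cite{GS}. Its use together with Lyapunov exponents of the steady flow appears in \cite{BGS,LZ}. Let $f_0\in C_c^\infty(\R^6)$ be admissible, so that $U$ is a smooth function of $\zeta=|x|^2$. Fix $0<E_1<M/R$ and let $\Omega=\{E<E_1\}$. This is a smooth bounded domain, invariant under $\Phi_t$, which contains the support of $f_0$.

\begin{lem}\label{lyap}
For every $j$ and every $\eta>0$ there is $C$ such that $\|\Phi_t\|_{C^j(\overline\Omega)}\le Ce^{\eta|t|}$.
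\end{lem}

\begin{proof}
Along any orbit, $\ddot\zeta=4E-W(\zeta)$, where $W=4U+2rU'$ and $W_\zeta=4\pi\rho+M(r)/r^3>0$. So $\zeta(t)$ is periodic or constant. A variation of the orbit satisfies
$$\delta\ddot\zeta+W_\zeta\,\delta\zeta=4\,\delta E,\qquad
\delta\ddot x+\omega(\zeta)\,\delta x=-\omega'(\zeta)\,\delta\zeta\;x,\qquad\omega=U'/r>0 ,$$
and $\delta E$ is constant. Each of the two homogeneous equations is a Hill equation. It either has a constant positive coefficient, or has a nonzero solution bounded on $\R$, namely $\dot\zeta$ for the first and a component of $x$ for the second. So all Floquet multipliers have modulus one, and $d\Phi_t$ grows at most polynomially at every point.

Hence every $p\in\overline\Omega$ has a neighbourhood and a time $t_p\ge1$ such that $\|d\Phi_{t_p}\|<e^{\eta t_p}$ on that neighbourhood. A finite subcover and the chain rule give the claim for $j=1$ and $t\ge0$. Negative times follow by reversibility. Higher derivatives solve the same variational equation, with a source that is polynomial in the lower derivatives. They are bounded by induction on $j$, since $\eta$ is arbitrary.
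\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
We work with functions that vanish outside $\Omega$ and are even under $(x,v)\mapsto(-x,-v)$. Let $\phi_g$ be the potential of $g$. The perturbation $g=f-f_0$ solves
\begin{equation}\label{pert}
\partial_tg=\mathcal Lg+\nabla\phi_g\cdot\nabla_vg,\qquad\mathcal L=-D+\mathcal K,\qquad\mathcal Kg=\nabla\phi_g\cdot\nabla_vf_0 .
\end{equation}

{\it Step 1. A dominant eigenvalue.} The operator $\mathcal K$ maps $H^j$ to $H^{j+1}$ and is compact on $L^2$. The group $e^{-tD}$ is unitary, so $e^{t\mathcal L}$ has essential spectral radius at most $1$. The given growing mode is even, and it lies in $L^2$ because $\nabla\phi\cdot\nabla_vf_0$ does. Hence $\mathcal L$ has an eigenvalue $\lambda_1$ of maximal real part $\sigma>0$, and $\|e^{t\mathcal L}\|_{L^2\to L^2}\le Ce^{3\sigma t/2}$ for $t\ge0$ \cite[Ch.~V]{EN}.

Let $g_1$ be an eigenfunction, taken real if $\lambda_1$ is real. By Lemma \ref{lyap}, the operator $(\lambda_1+D)^{-1}$, given by the Laplace integral along the flow, preserves every $H^j$. So $g_1=(\lambda_1+D)^{-1}\mathcal Kg_1$ is smooth. We also have $\|\operatorname{Re}(e^{\lambda_1t}g_1)\|_{L^2}\ge c_1e^{\sigma t}$ with $c_1>0$, because $\operatorname{Re}g_1$ and $\operatorname{Im}g_1$ are independent when $\lambda_1$ is not real.

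{\it Step 2. The initial data.} The function $h=(\lambda_1+D)^{-1}\phi_{g_1}$ is smooth and even on $\overline\Omega$. Since $D$ is a derivation of the Poisson bracket and $Df_0=0$, we have
$$g_1=\nabla_xh\cdot\nabla_vf_0-\nabla_vh\cdot\nabla_xf_0 .$$
Cut off $h$ by a function of $E$ that equals $1$ near the support of $f_0$. Let $\Psi_\ve$ be the flow of the vector field $(-\nabla_v\operatorname{Re}h,\nabla_x\operatorname{Re}h)$, and put $f^\ve(0)=f_0\circ\Psi_\ve$. This is an even rearrangement of $f_0$, and $g(0)=\ve\operatorname{Re}g_1+O(\ve^2)$ in every $C^m$. The solution is smooth and even, and it continues as long as its support and its $H^5$ norm stay bounded.

{\it Step 3. An energy estimate.} By Lemma \ref{lyap},
$$\tn g^2=\int_0^\infty e^{-\sigma\tau/2}\|g\circ\Phi_{-\tau}\|_{H^5}^2\,d\tau$$
defines a norm equivalent to that of $H^5$. An integration by parts in $\tau$ shows that the term $-Dg$ contributes at most $\frac\sigma2\tn g^2$ to $\frac d{dt}\tn g^2$.

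The field $(0,\nabla\phi_g)$ is divergence free. So is its push-forward $Z_\tau$ by $\Phi_\tau$, and $\|Z_\tau\|_{H^5(\Omega)}\le C_\eta e^{\eta\tau}\|g\|_{H^5}$ for every $\eta>0$. In dimension six we have the standard commutator estimate
$$|\langle Z_\tau\cdot\nabla k,k\rangle_{H^5}|\le C\|Z_\tau\|_{H^5(\Omega)}\|k\|_{H^5}^2$$
for $k$ compactly supported in $\Omega$. Applied to $k=g\circ\Phi_{-\tau}$, it shows that the nonlinear term contributes at most $C\tn g^3$. Finally, $\|\mathcal Kg\|_{H^5}\le C\|g\|_{H^4}$, which we interpolate between $L^2$ and $H^5$. Hence there is $c_0>0$ such that
\begin{equation}\label{energy}
\frac d{dt}\tn g\le\frac\sigma2\tn g+C\|g\|_{L^2}
\end{equation}
as long as $\tn g\le c_0$ and $g$ is compactly supported in $\Omega$.

{\it Step 4. The bootstrap.} Define $t_\ve$ by $\ve e^{\sigma t_\ve}=\nu$, where $\nu>0$ is a small constant. Consider the largest interval $[0,t_*]\subset[0,t_\ve]$ on which
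$$\tn g\le c_0,\qquad\operatorname{supp}g\subset\{E\le E_1/2\},\qquad\|g\|_{L^2}\le2\|g_1\|_{L^2}\,\ve e^{\sigma t}.$$
On this interval (\ref{energy}) gives $\|g\|_{H^5}\le C\ve e^{\sigma t}$. Along the characteristics of (\ref{vp}) we have $\dot E=-v\cdot\nabla\phi_g$, so $E\le C\nu$ on the support of $f$. Duhamel's formula for (\ref{pert}) gives
$$\|g(t)-\ve\operatorname{Re}(e^{\lambda_1t}g_1)\|_{L^2}\le C\ve^2e^{3\sigma t/2}+C\int_0^te^{3\sigma(t-t')/2}\ve^2e^{2\sigma t'}dt'\le C\ve^2e^{2\sigma t}.$$
The constants do not depend on $\ve$ or $\nu$. For small $\nu$ all three conditions therefore hold strictly, and so $t_*=t_\ve$. At that time $\|g\|_{L^2}\ge c_1\nu/2$ and $\|g\|_{L^\infty}\le C\nu$. It follows that $\|g(t_\ve)\|_{L^1}\ge c\nu$.

{\it Step 5. Translations.} Suppose that $\|f^\ve(t_\ve)-f_0(\cdot-z)\|_{L^1}\le\eta$. By evenness the same holds with $-z$ in place of $z$, so $\|f_0(\cdot-z)-f_0(\cdot+z)\|_{L^1}\le2\eta$. Since $f_0\neq0$ has compact support, this forces $z\to0$ as $\eta\to0$. For $\eta$ below some $\ve_0>0$, independent of $\ve$, we would get $\|g(t_\ve)\|_{L^1}<c\nu$. This contradicts Step 4.
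\end{proof}

\begin{proof}[Proof of Corollary \ref{c5}]
The state $f_0$ is (\ref{soft}) with $s=0$. Take $s_j\to0$ with $s_j>0$. By Lemma \ref{ode}, the states with parameters $s=s_j$, $\delta=0$ and the same $\kappa$ have finite radius for large $j$. By Theorem \ref{t2}, we can choose $0<\delta_j<1/j$ such that the state $f_j$ with parameters $(s_j,\delta_j)$ has a growing mode. It is smooth and compactly supported, so Theorem \ref{t4} applies to it.

The potentials converge locally uniformly, the supports are uniformly bounded, and $f_j\le CL^{-s_j}$. Dominated convergence gives $f_j\to f_0$ in $L^p$ for $p<\infty$.

To estimate $\beta_j$, let $\tilde F(E,L)=\int_E^0F_j(E',L)\,dE'$ for $E<0$, and let $\tilde F=0$ otherwise. Integrating by parts in $v_r$ and in $v_t$, we get
$$\int v_r^2f_j\,dv=\int\tilde F\,dv,\qquad\int v_t^2f_j\,dv=\int\big(2\tilde F+L\tilde F_L\big)\,dv .$$
Since $-s_j\tilde F\le L\tilde F_L\le0$, it follows that $0\le\beta_j(r)\le s_j/2$.
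\end{proof}

\end{document}
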